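\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\length}{\mathsf{len}}
\newcommand{\dsup}{d_{\mathrm{sup}}}
\newcommand{\h}{\widehat}
\newcommand{\sm}{\smallsetminus}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Shortest paths and asphericity]{Shortest paths and asphericity in two-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete two-dimensional metric space of nonpositive curvature, in the sense of Alexandrov or, more generally, of Busemann. We show that every subset of $X$ is aspherical. This proves the nonpositively curved case of a conjecture of Lytchak and Stadler, and extends the theorem of Cannon, Conner and Zastrow on planar sets. The proof shows that each path in a compact subset of the universal cover, rectifiable or not, is homotopic to a unique shortest path, which moves continuously with its endpoints. As an application, we show that a subset of any two-dimensional simplicial complex is aspherical if and only if the largest subcomplex it contains is aspherical.
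\end{abstract}

\maketitle

\section{Introduction}

Cannon, Conner and Zastrow \cite{CCZ} proved, following earlier work of Zastrow, that every subset of the plane is aspherical. They also reproved the asphericity of one-dimensional sets \cite{CF57} by pulling paths tight. Shortest paths, possibly of infinite length, were constructed in Jordan domains by Bourgin and Renz \cite{BR}, in arbitrary plane domains by Hoehn, Oversteegen and Tymchatyn \cite{HOT}, and in plane continua by Kent \cite{Kent}, who deduced from them another proof that planar sets are aspherical. The last two constructions depend on cutting the plane along lines.

Beyond surfaces, Ricks \cite{Ricks} and Lytchak and Stadler \cite{LS} studied the intrinsic geometry of subsets of two-dimensional CAT(0) spaces. It is shown in \cite{LS} that the higher \emph{Lipschitz} homotopy groups of such a subset vanish, and hence that it is aspherical if it is a neighborhood retract. Lytchak and Stadler conjectured that every subset of a two-dimensional aspherical space is aspherical \cite[Conjecture 1]{LS}, and they singled out the case of nonpositive curvature. The conjecture generalizes Whitehead's question \cite{Wh} about subcomplexes of aspherical $2$-complexes.

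In Theorem~\ref{thm:main1} we prove the conjecture for nonpositively curved spaces. In Theorem~\ref{thm:main4} we show that for simplicial complexes, with no curvature hypothesis, it reduces to Whitehead's question. We do not address it for other spaces. Both results rest on a theory of shortest paths, summarized in Theorem~\ref{thm:main2}.

We first fix terminology. A \emph{Busemann space} is a geodesic metric space in which $t \mapsto d(c(t),c'(t))$ is convex for all constant speed geodesics $c,c'$ defined on $[0,1]$. Every CAT(0) space is a Busemann space. Two points $x,y$ of a Busemann space are joined by a unique geodesic, the \emph{segment} $\overline{xy}$. A \emph{nonpositively curved space} is a complete connected metric space in which each point has a neighborhood that is a Busemann space. Local compactness is not assumed. As in \cite{Kleiner,LS}, $\dim X$ is the supremum of the covering dimensions of the compact subsets of $X$. A space $A$, connected or not, is \emph{aspherical} if $\pi_n(A,p)=0$ for all $p \in A$ and $n \geq 2$. Homology is singular with integer coefficients, and homotopies of paths fix the endpoints.

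The principal result of the paper is the following. It is proved in Section~\ref{sec:proof12}.

\begin{thm}
\label{thm:main1}
Let $X$ be a Busemann space or a nonpositively curved space, with $\dim X \leq 2$. Then every subset of $X$ is aspherical.

In fact, if $Z$ is a simply connected Peano continuum and $z_0 \in Z$, then every map $f: Z \to X$ is null-homotopic in $f(Z)$, relative to $z_0$.
\end{thm}

The round sphere in $\mathbb{R}^3$ shows that the bound on dimension is needed. Passing from the neighborhoods of a set to the set itself is not a formality even in dimension two: there is a two-dimensional simply connected cell-like Peano continuum which is not aspherical \cite{EKR}.

\subsection{Efficient paths}

Let $X$ be a Busemann space, and write $L(\gamma) \in [0,\infty]$ for the length of a path $\gamma$. Call a path \emph{straight} if its length is the distance between its endpoints, that is, if it runs monotonically along a segment or is constant. We adapt a definition from \cite{HOT}.

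\begin{defn*}
A path $\lambda$ in $A \subset X$ is \emph{efficient} if $\lambda\res_{[s,t]}$ is straight whenever the segment $\overline{\lambda(s)\lambda(t)}$ lies in $A$ and is homotopic in $A$ to $\lambda\res_{[s,t]}$.
\end{defn*}

Lengths which are finite on all paths appear in \cite{Morse,CCZ,HOTpar}. We use one suited to the convexity of the metric. With $\dsup$ the uniform distance between paths in $X$, put
\[ L_\delta(\gamma) = \inf\{L(\eta): \dsup(\gamma,\eta) < \delta\}, \qquad
\length(\gamma) = \int_0^\infty \bigl(1-e^{-L_\delta(\gamma)}\bigr)\,d\delta . \]
The quantity $L_\delta$ is a form of the approximate variation of \cite{Fr,Ch}. A path $\gamma: [0,1] \to X$ is \emph{normalized} if $\length(\gamma\res_{[0,s]}) = s\,\length(\gamma)$ for all $s$. We will see that every path has a unique normalized parameterization.

A set is \emph{boundedly compact} if its closed bounded subsets are compact.

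\begin{thm}
\label{thm:main2}
Let $X$ be a Busemann space with $\dim X \leq 2$, and let $A \subset X$ be boundedly compact. For a path $\gamma$ in $A$, let $[\gamma]$ be its homotopy class in $A$.
\begin{enumerate}
\item $[\gamma]$ contains exactly one normalized efficient path $\lambda_\gamma$.
\item A path in $[\gamma]$ is efficient if and only if it minimizes $\length$ in $[\gamma]$. If $[\gamma]$ contains a rectifiable path, this is also equivalent to minimizing $L$.
\item If $Z$ is a locally path connected metric space and $F: Z \times [0,1] \to A$ is continuous, then $z \mapsto \lambda_{F(z,\cdot)}$ is continuous with respect to $\dsup$.
\item Two paths in $A$ which are homotopic in the $\varepsilon$-neighborhood of $A$ for every $\varepsilon>0$ are homotopic in $A$.
\end{enumerate}
\end{thm}

This is also proved in Section~\ref{sec:proof12}. For the planar versions see \cite{Kent}, and \cite{FZ} for (4). Since $A$ is closed, the theorem is a counterpart of the result of \cite{HOT} on open sets, and does not contain it.

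The route from shortest paths to asphericity is that of \cite{CCZ,Kent}. Two new arguments take the place of planar separation. For existence, we observe that replacing a subpath by a segment increases none of the numbers $L_\delta$. For uniqueness, we find chords in the universal covers of shrinking neighborhoods of $A$, all passing over one point, so that they cannot degenerate in the limit.

\subsection{Homology and subsets of complexes}

Planar sets have locally free fundamental groups and no higher homology (cf.\ \cite{FZ,CCZ}). In Section~\ref{sec:proof3} we extend these facts as well.

\begin{thm}
\label{thm:main3}
Let $X$ be a complete CAT(0) space with $\dim X \leq 2$, and let $A \subset X$ be arbitrary. Then $\pi_1(A,p)$ is locally free for each $p \in A$, and $H_n(A)=0$ for $n \geq 2$. If $A$ is compact, then $\pi_1(A,p)$ embeds in the limit of an inverse sequence of finitely generated free groups.
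\end{thm}

The next theorem, proved in Section~\ref{sec:proof4}, involves no curvature.

\begin{thm}
\label{thm:main4}
Let $X$ be a simplicial complex of dimension at most two, let $A \subset X$ be arbitrary, and let $K$ be the union of the closed simplices contained in $A$. Then $A$ is aspherical if and only if $K$ is, and $H_n(K) \to H_n(A)$ is an isomorphism for $n \geq 2$.

In particular, all subsets of $X$ are aspherical if and only if all subcomplexes of $X$ are.
\end{thm}

Finally, we record two consequences of Theorem~\ref{thm:main1} in continuum theory.

\begin{cor}
\label{cor:continua}
\leavevmode
\begin{enumerate}
\item Every simply connected Peano continuum in a space $X$ as in Theorem~\ref{thm:main1} is an absolute retract.
\item Every subset of a product of two one-dimensional metric spaces is aspherical.
\end{enumerate}
\end{cor}

\section{Preliminaries on lengths and supports}

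In this section $X$ is a Busemann space. Balls in $X$ are convex, and the uniform distance between two constant speed segments is attained at an endpoint. So segments depend continuously on their endpoints, and star-shaped sets are contractible. A unit speed local geodesic $c$ is a geodesic, because $d(c(0),c(t))$ is convex and $1$-Lipschitz in $t$, and equals $t$ for small $t$.

\subsection{The function $\length$}

An inscribed polygon shows that $L_\delta(\gamma)$ is finite. It is nonincreasing in $\delta$ and vanishes for $\delta > \diam\gamma$, so $\length(\gamma)$ is finite. Write $\sigma \preceq \gamma$ if $L_\delta(\sigma) \leq L_\delta(\gamma)$ for all $\delta>0$.

\begin{lem}
\label{lem:len}
Let $\gamma,\gamma'$ be paths in $X$.
\begin{enumerate}
\item If $\dsup(\gamma,\gamma') \leq \varepsilon$, then $L_{\delta+\varepsilon}(\gamma') \leq L_\delta(\gamma)$ and $|\length(\gamma)-\length(\gamma')| \leq \varepsilon$. The set $\{\sigma: \sigma \preceq \gamma\}$ is closed under uniform limits.
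\item $L_\delta(\gamma \circ h) = L_\delta(\gamma)$ for each nondecreasing surjection $h: [0,1] \to [0,1]$.
\item If $t_0 < \dots < t_m$, then $L_\delta(\gamma) \geq \sum_{i=1}^m \bigl(d(\gamma(t_{i-1}),\gamma(t_i)) - 2\delta\bigr)$. Hence $L_\delta(\gamma) \to L(\gamma)$ as $\delta \to 0$.
\item The function $s \mapsto \length(\gamma\res_{[0,s]})$ is continuous and nondecreasing. It is constant on an interval if and only if $\gamma$ is.
\item If $\gamma'$ results from $\gamma$ by replacing $\gamma\res_{[s,t]}$ with $\overline{\gamma(s)\gamma(t)}$, then $\gamma' \preceq \gamma$. Moreover, $\length(\gamma') < \length(\gamma)$ unless $\gamma\res_{[s,t]}$ is straight.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the first inequality follows from the triangle inequality, and the second by integration, since the integrand is at most $1$. If $\sigma_n \preceq \gamma$ and $\sigma_n \to \sigma$, then $L_\delta(\sigma) \leq \inf_{\delta'<\delta} L_{\delta'}(\gamma) = L_\delta(\gamma)$.

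Part (2) is clear for homeomorphisms. In general choose homeomorphisms $h_n$ converging uniformly to $h$. Then $\gamma h_n \to \gamma h$ and $\gamma h h_n^{-1} \to \gamma$, so (1) applies. Part (3) follows from the triangle inequality and $L_\delta \leq L$.

In (4), continuity follows from (1) applied to the paths $u \mapsto \gamma(su)$. The rest follows from (2), (3) and the inequality $L_\delta(\gamma\res_{[0,t]}) \geq L_\delta(\gamma\res_{[0,s]}) + L_\delta(\gamma\res_{[s,t]})$.

For (5), let $\eta$ be rectifiable with $\dsup(\gamma,\eta)<\delta$, and form $\eta'$ by replacing $\eta\res_{[s,t]}$ with $\overline{\eta(s)\eta(t)}$. We run both segments at constant speed. By convexity of the metric, $\dsup(\gamma',\eta')<\delta$. Also $L(\eta') \leq L(\eta)$, and
\[ L(\eta') \leq L(\eta) - \bigl( L_\delta(\gamma\res_{[s,t]}) - d(\gamma(s),\gamma(t)) - 2\delta \bigr). \]
If $\gamma\res_{[s,t]}$ is not straight, then by (3) the term in parentheses is positive for all small $\delta$. Now take the infimum over $\eta$.
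\end{proof}

For a nonconstant path $\gamma$, put $g(s) = \length(\gamma\res_{[0,s]})/\length(\gamma)$. By (4), there is a unique path $\gamma^*$ with $\gamma = \gamma^* \circ g$. For constant $\gamma$ put $\gamma^* = \gamma$. By (2), $\gamma^*$ is normalized and $(\gamma \circ h)^* = \gamma^*$. The paths $\gamma$ and $\gamma^*$ are homotopic within their common image.

\begin{lem}
\label{lem:compact}
Let $\gamma_n$ be normalized paths in a boundedly compact set $A \subset X$, with bounded initial points. If $\sup_n L_\delta(\gamma_n) < \infty$ for every $\delta>0$, then a subsequence converges uniformly to a normalized path in $A$.
\end{lem}

\begin{proof}
Since $\diam\gamma_n \leq L_1(\gamma_n)+2$, the paths lie in a compact subset of $A$. Fix $j \geq 1$. Starting at $0$, cut $\gamma_n$ each time it first reaches distance $1/j$ from the previous cut point. The pieces have diameter at most $2/j$. By Lemma~\ref{lem:len}(3) with $\delta = 1/(4j)$, their number has a bound $M_j$ independent of $n$.

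Let $h_{n,j}$ be an increasing homeomorphism of $[0,1]$ taking the parameter intervals of the pieces to intervals of equal length, and let $h_n = \sum_j 2^{-j}h_{n,j}$. If $0 \leq h_n(t)-h_n(s) < 2^{-j}/M_j$, then $[s,t]$ contains none of these parameter intervals, so $d(\gamma_n(s),\gamma_n(t)) \leq 4/j$. Thus the paths $\eta_n = \gamma_n \circ h_n^{-1}$ are equicontinuous, and we may assume $\eta_n \to \eta$ uniformly.

We claim that $\gamma_n = \eta_n^*$ converges to $\eta^*$. This is clear if $\eta$ is constant. Otherwise write $\eta_n = \eta_n^* \circ g_n$ and $\eta = \eta^* \circ g$ as above. By Lemma~\ref{lem:len}(1), $g_n \to g$ uniformly. Since $g_n$ is onto,
\[ \dsup(\eta_n^*,\eta^*) = \dsup(\eta_n,\eta^* \circ g_n) \leq \dsup(\eta_n,\eta) + \dsup(\eta^* \circ g,\eta^* \circ g_n) \to 0. \qedhere \]
\end{proof}

\subsection{Supports in covering spaces}
\label{sec:supports}

Assume now that $\dim X \leq 2$. Let $U \subset X$ be open and connected, and let $\varphi: E \to U$ be a connected covering. Give $E$ the length metric in which a path has the length of its projection. If the open ball $B(\varphi(x),R)$ lies in $U$, then $\varphi$ maps $B(x,R)$ isometrically onto it, because balls in $X$ are convex.

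For CAT(0) spaces, the results of this subsection are known; see \cite{Kleiner,BKS,Huang} and the account of support sets in \cite{LS}, whose arguments we follow. We need them in $E$, which is in general neither complete nor a Busemann space, so we give the proofs.

\begin{lem}
\label{lem:dim}
$H_n(V,W)=0$ for all $n \geq 3$ and all open sets $W \subset V \subset E$.
\end{lem}

\begin{proof}
First let $E=X$. A given class is carried by a compact pair $(C,C_0) \subset (V,W)$. Choose $\varepsilon>0$ so that the $\varepsilon$-neighborhoods of $C$ and $C_0$ lie in $V$ and $W$. Take a finite open cover of $C$ of mesh less than $\varepsilon$ whose nerve $P$ has dimension at most $2$. Let $f: C \to P$ be given by a partition of unity, and let $P_0$ be the smallest subcomplex containing $f(C_0)$.

Define $g: P \to X$ by sending each vertex to a point of the corresponding set, edges to segments, and triangles to geodesic cones. If $x$ belongs to all the sets spanning a simplex, then $g$ maps that simplex into $B(x,\varepsilon)$. So $g$ maps $(P,P_0)$ to $(V,W)$, and segments provide a homotopy of pairs from $gf$ to the inclusion. As $H_n(P,P_0)=0$, the class is zero.

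In general we may assume that $V$ is the union of $W$ and finitely many open sets on which $\varphi$ is one-to-one. Add these sets one at a time, using excision, the first case, and the exact sequence of a triple.
\end{proof}

\begin{defn*}
Let $c$ be a singular $2$-chain in $E$ whose boundary lies in a compact set $\Gamma$. The \emph{support} of $c$ (off $\Gamma$) is the set $S$ of all $x \in E \sm \Gamma$ such that $c$ is nonzero in $H_2(E,E \sm \{x\})$.
\end{defn*}

\begin{lem}
\label{lem:carry}
The set $S \cup \Gamma$ is compact. If $O \supset S \cup \Gamma$ is open, then $c$ differs by a boundary from a chain in $O$.
\end{lem}

\begin{proof}
Say that $c$ \emph{vanishes} on a closed subset $F$ of $E$, disjoint from $\Gamma$, if $c$ is zero in $H_2(E,E \sm F)$. This property passes to closed subsets. It passes to a union $F_1 \cup F_2$ by the Mayer--Vietoris sequence, since $H_3(E,E \sm (F_1 \cap F_2))=0$.

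If $x \notin S \cup \Gamma$, then $c$ differs by a boundary from a chain missing $x$, so $c$ vanishes on a closed ball about $x$. Hence $S \cup \Gamma$ is closed. It lies in $|c| \cup \Gamma$, where $|c|$ is the image of $c$, so it is compact. Finally, cover $|c| \sm O$ by the interiors of finitely many balls on which $c$ vanishes. The remainder of $E \sm O$ is a closed set missing $|c|$. Therefore $c$ vanishes on $E \sm O$.
\end{proof}

For $v,w \in X$ put
\[ O(v,w) = \{z \in X: w \notin \overline{vz}\}. \]
This is an open subset of $X \sm \{w\}$. It is star-shaped about $v$, or empty if $v=w$. In either case its first homology is zero.

\begin{lem}
\label{lem:extend}
Let $x \in S$ and $w = \varphi(x)$. Let $r>0$ satisfy $B(w,2r) \subset U$ and $B(x,2r) \cap \Gamma = \emptyset$, and put $\Sigma = \{z \in S: d(x,z)=r\}$.
\begin{enumerate}
\item If $O$ is open and $\varphi(\Sigma) \subset O \subset X \sm \{w\}$, then $H_1(O) \to H_1(X \sm \{w\})$ is nonzero.
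\item For each $v \in X$ there is $z \in \Sigma$ with $d(v,\varphi(z)) = d(v,w)+r$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $O' = B(x,2r) \cap \varphi^{-1}(O)$, and
\[ G_1 = B(x,r) \cup O', \qquad G_2 = \{z: d(x,z)>r\} \cup O'. \]
These two open sets cover $S \cup \Gamma$ and meet in $O'$, and $\Gamma \subset G_2 \subset E \sm \{x\}$. By Lemma~\ref{lem:carry}, the nonzero class of $c$ in $H_2(E,E \sm \{x\})$ comes from $H_2(G_1 \cup G_2,G_2) \cong H_2(G_1,O')$. Since $\varphi$ embeds $G_1$ as an open subset of $X$, excision shows that $H_2(X,O) \to H_2(X,X \sm \{w\})$ is nonzero. As $X$ is contractible, this proves (1).

By (1), $\varphi(\Sigma)$ is not contained in $O(v,w)$, which is (2).
\end{proof}

\begin{cor}
\label{cor:indep}
Two $2$-chains with the same boundary have the same support.
\end{cor}

\begin{proof}
It suffices to show that a cycle has empty support off $\Gamma=\emptyset$. This support is compact, and by Lemma~\ref{lem:extend}(2) the function $d(v,\varphi(\cdot))$ has no maximum on it.
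\end{proof}

\section{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}
\label{sec:proof12}

Until Section~\ref{sec:conclusion}, $X$ is a Busemann space with $\dim X \leq 2$.

\subsection{Lifts of segments}

The following lemma replaces the planar device, used in \cite{HOT}, of revolving a line about a point. Let $\varphi: E \to U$ be as in Section~\ref{sec:supports}.

\begin{lem}
\label{lem:chord}
Let $\alpha,\beta$ be paths in $E$ with the same endpoints, and let $\Gamma$ be the union of their images. Suppose $\partial c = \alpha-\beta$, and let $y$ be in the support $S$ of $c$. Then for each $\varepsilon>0$ some segment in $U$ has a lift which passes through $y$, and whose endpoints are either both within $\varepsilon$ of the image of $\alpha$, or both within $\varepsilon$ of the image of $\beta$.
\end{lem}

\begin{proof}
Let $w = \varphi(y)$ and $Q = S \cup \Gamma$. Since $Q$ is compact, we can choose $r>0$ such that $2r < \min\{\varepsilon,d(y,\Gamma)\}$ and $B(\varphi(x),2r) \subset U$ for all $x \in Q$. Let $\Sigma = \{z \in S: d(y,z)=r\}$.

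By a \emph{ray} we mean a sequence $y=x_0,x_1,\dots,x_m$ in $Q$, with $m \geq 1$, such that $d(x_{i-1},x_i)=r$ for each $i$ and $d(w,\varphi(x_m))=mr$. Joining consecutive points of a ray gives a lift of the segment $\overline{w\varphi(x_m)}$. Let $\Sigma_\alpha \subset \Sigma$ consist of the points $x_1$ of those rays which end at distance at most $2r$ from the image of $\alpha$, and define $\Sigma_\beta$ likewise. These sets are compact, since $Q$ is compact and $m \leq \diam\varphi(Q)/r$. A ray with $d(x_m,\Gamma)>2r$ can be prolonged, by Lemma~\ref{lem:extend}(2) applied at $x_m$. Hence $\Sigma = \Sigma_\alpha \cup \Sigma_\beta$.

Call $u,z \in \Sigma$ \emph{opposite} if $w \in \overline{\varphi(u)\varphi(z)}$. Suppose that neither $\Sigma_\alpha$ nor $\Sigma_\beta$ contains an opposite pair. If there is a point $u \in \Sigma_\alpha \cap \Sigma_\beta$, then $\varphi(\Sigma) \subset O(\varphi(u),w)$, contrary to Lemma~\ref{lem:extend}(1). Otherwise $\varphi(\Sigma_\alpha)$ and $\varphi(\Sigma_\beta)$ are disjoint compact sets, each contained in a set of the form $O(v,w)$. Choose disjoint open neighborhoods of them inside these two sets. The union of the neighborhoods again contradicts Lemma~\ref{lem:extend}(1).

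So one of $\Sigma_\alpha,\Sigma_\beta$ contains an opposite pair. The two corresponding rays together project to a local geodesic, hence to a segment, and they form the required lift.
\end{proof}

\subsection{Existence and uniqueness}

Fix a boundedly compact set $A \subset X$, and let $U_k$ be its open $\frac1k$-neighborhood. For paths $\alpha,\beta$ in $A$ with the same endpoints, write $\alpha \approx \beta$ if they are homotopic in $U_k$ for every $k$. This relation respects concatenation and reversal. Its classes are closed under uniform limits, since paths in $A$ with the same endpoints and $\dsup(\alpha,\beta)<\frac1k$ are homotopic in $U_k$ along segments.

\begin{defn*}
A path $\sigma$ in $A$ is \emph{taut} if $\sigma\res_{[s,t]}$ is straight whenever $\overline{\sigma(s)\sigma(t)} \subset A$ and $\sigma\res_{[s,t]} \approx \overline{\sigma(s)\sigma(t)}$.
\end{defn*}

It will turn out that $\approx$ is homotopy in $A$, so that taut means efficient.

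\begin{lem}
\label{lem:exist}
For each path $\gamma$ in $A$ there is a normalized taut path $\sigma$ with $\sigma \approx \gamma$ and $\sigma \preceq \gamma$.
\end{lem}

\begin{proof}
The set of paths $\sigma$ in $A$ with $\sigma \approx \gamma$ and $\sigma \preceq \gamma$ contains $\gamma$, and is closed under normalization and uniform limits. By Lemmas \ref{lem:len}(1) and \ref{lem:compact}, $\length$ attains its minimum on this set at a normalized path. That path is taut by Lemma~\ref{lem:len}(5).
\end{proof}

\begin{prop}
\label{prop:unique}
If $\sigma$ and $\tau$ are normalized taut paths and $\sigma \approx \tau$, then $\sigma=\tau$.
\end{prop}

\begin{proof}
Let $E_k$ be the universal cover of the component of $U_k$ containing $\sigma(0)$, realized as the space of homotopy classes of paths starting at $\sigma(0)$. For $k \geq l$, inclusion induces a $1$-Lipschitz map $\rho_{k,l}: E_k \to E_l$ commuting with the projections to $X$. Let $\h\sigma_k,\h\tau_k$ be the lifts of $\sigma,\tau$ starting at the base point of $E_k$. They have the same endpoints, and $\rho_{k,l}$ carries them to $\h\sigma_l,\h\tau_l$. Let $\Gamma_k$ be the union of their images. Let $S_k$ be the support off $\Gamma_k$ of a chain with boundary $\h\sigma_k-\h\tau_k$. By Corollary~\ref{cor:indep}, the choice of chain does not matter. Suppose that $\sigma \neq \tau$.

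\smallskip
\emph{Step 1: $S_m \neq \emptyset$ for some $m$.}
Consider the paths $\h\sigma = (\h\sigma_k)_k$ and $\h\tau = (\h\tau_k)_k$ in $\prod_k E_k$. If $\h\sigma(s)=\h\sigma(t)$, then $\sigma\res_{[s,t]}$ is equivalent to a constant path, so it is constant by tautness. As $\sigma$ is normalized, $\h\sigma$ is therefore constant or one-to-one. The same holds for $\h\tau$. Since they have the same endpoints and $\sigma \neq \tau$, both are one-to-one. If the arc $\h\sigma$ were contained in the arc $\h\tau$, these arcs would coincide, and $\sigma,\tau$ would be normalized parameterizations of one path. So there are $0<a<b<1$ such that $\h\sigma([a,b])$ misses $\h\tau$.

Divide the loop $\h\sigma * \h\tau^{-1}$ into four cyclically consecutive paths: the three thirds of $\h\sigma\res_{[a,b]}$, and the remainder. The first and third are disjoint, and so are the second and fourth. By compactness, for some $m$ their images $P_1,\dots,P_4$ in $E_m$ satisfy $P_1 \cap P_3 = P_2 \cap P_4 = \emptyset$. Define $f: E_m \to \mathbb{R}^2$ by
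\[ f(x) = \bigl(d(x,P_1)-d(x,P_3),\ d(x,P_2)-d(x,P_4)\bigr). \]
It maps $P_1,\dots,P_4$ into the open left, lower, right and upper half-planes, respectively. Thus the image of the loop winds once around $0$, and $\h\sigma_m-\h\tau_m$ does not bound in the neighborhood $f^{-1}(\mathbb{R}^2 \sm \{0\})$ of $\Gamma_m$. By Lemma~\ref{lem:carry}, $S_m \neq \emptyset$. Fix $y \in S_m$, and note that $y \notin \Gamma_m$.

\smallskip
\emph{Step 2: for each $k \geq m$ there is $y_k \in S_k$ with $\rho_{k,m}(y_k)=y$.}
Otherwise the closed set $\rho_{k,m}^{-1}(y)$ misses $S_k \cup \Gamma_k$. By Lemma~\ref{lem:carry}, $\h\sigma_k-\h\tau_k$ then bounds a chain missing this set. The image of that chain in $E_m$ has boundary $\h\sigma_m-\h\tau_m$ and misses $y$. This contradicts $y \in S_m$.

\smallskip
\emph{Step 3: passage to the limit.}
Apply Lemma~\ref{lem:chord} at $y_k$ with $\varepsilon=\frac1k$. We pass to a subsequence, and exchange $\sigma$ and $\tau$ if necessary. This gives constant speed segments $J_k \subset U_k$ with lifts $\h J_k$ through $y_k$, which begin within $\frac1k$ of $\h\sigma_k(s_k)$ and end within $\frac1k$ of $\h\sigma_k(t_k)$, where $s_k \leq t_k$, $s_k \to s$ and $t_k \to t$. The segments $J_k$ converge uniformly to $J = \overline{\sigma(s)\sigma(t)}$. Since $A$ is closed, $J \subset A$.

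Fix $l \geq m$. The paths $\rho_{k,l} \circ \h J_k$ are lifts of $J_k$ whose endpoints converge to $\h\sigma_l(s)$ and $\h\sigma_l(t)$. By continuity of path lifting, they converge uniformly to the lift of $J$ which begins at $\h\sigma_l(s)$. Hence that lift ends at $\h\sigma_l(t)$, and for $l=m$ it passes through $y$.

As $l$ is arbitrary, $J \approx \sigma\res_{[s,t]}$. By tautness, $\sigma\res_{[s,t]}$ is a parameterization of $J$. The lift of $J$ to $E_m$ just considered therefore has image $\h\sigma_m([s,t])$. So $y \in \Gamma_m$, a contradiction.
\end{proof}

\begin{cor}
\label{cor:min}
Each $\approx$-class contains exactly one normalized taut path $\sigma$, and $\sigma \preceq \gamma$ for all $\gamma$ in the class. A path is taut if and only if it minimizes $\length$ in its class.
\end{cor}

\begin{proof}
The first sentence combines Lemma~\ref{lem:exist} and Proposition~\ref{prop:unique}. Normalization preserves tautness, so taut paths minimize $\length$. The converse follows from Lemma~\ref{lem:len}(5).
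\end{proof}

\subsection{Continuity}

\begin{lem}
\label{lem:cont}
Let $\sigma$ and $\sigma_n$ be normalized taut paths with $\sigma_n \approx \alpha_n * \sigma * \beta_n$, where $\alpha_n,\beta_n$ are paths in $A$ whose diameters tend to $0$. Then $\sigma_n \to \sigma$ uniformly.
\end{lem}

\begin{proof}
The paths $\gamma_n = \alpha_n * \sigma * \beta_n$ converge uniformly to a reparameterization of $\sigma$, and $\sigma_n \preceq \gamma_n$. By Lemma~\ref{lem:len}, $\limsup_n \length(\sigma_n) \leq \length(\sigma)$, and for each $\delta$ we have $L_\delta(\sigma_n) \leq L_{\delta/2}(\sigma)$ once $n$ is large. By Lemma~\ref{lem:compact}, every subsequence of $(\sigma_n)$ has a further subsequence converging to a normalized path $\tau$, and $\length(\tau) \leq \length(\sigma)$.

Along this subsequence the paths $\alpha_n^{-1} * \sigma_n * \beta_n^{-1}$, which are equivalent to $\sigma$, converge to a reparameterization of $\tau$. So $\tau \approx \sigma$. By Corollary~\ref{cor:min}, $\tau$ is taut and equals $\sigma$.
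\end{proof}

For maps between planar Peano continua, the next statement is due to Kent \cite{Kent}.

\begin{prop}
\label{prop:maps}
Let $Z$ be a connected, locally path connected metric space, and let $f,g: Z \to A$ be maps with $f(z_0)=g(z_0)$. If $f \circ \omega \approx g \circ \omega$ for every loop $\omega$ at $z_0$, then $f$ and $g$ are homotopic in $A$ relative to $z_0$.
\end{prop}

\begin{proof}
For $z \in Z$, choose a path $\omega$ from $z_0$ to $z$, and let $\sigma_z$ be the normalized taut path equivalent to $(f \circ \omega)^{-1} * (g \circ \omega)$. By hypothesis $\sigma_z$ does not depend on $\omega$, and $\sigma_{z_0}$ is constant.

If $z_n \to z$, there are paths $\omega_n$ from $z$ to $z_n$ with diameters tending to $0$, and $\sigma_{z_n} \approx (f \circ \omega_n)^{-1} * \sigma_z * (g \circ \omega_n)$. By Lemma~\ref{lem:cont}, $\sigma_{z_n} \to \sigma_z$ uniformly. So $(z,t) \mapsto \sigma_z(t)$ is the required homotopy.
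\end{proof}

\subsection{Conclusion of the proofs}
\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose $\alpha \approx \beta$, and view $\alpha * \beta^{-1}$ as a map $f: S^1 \to A$. Proposition~\ref{prop:maps}, with $g$ constant, shows that $f$ is null-homotopic in $A$. This proves (4). Hence the taut paths are exactly the efficient ones, and Corollary~\ref{cor:min} gives (1) and the first statement of (2).

By Corollary~\ref{cor:min} and Lemma~\ref{lem:len}(3), efficient paths minimize $L$. Conversely, a rectifiable path which is not efficient can be strictly shortened within its class. This completes (2).

For (3), let $z_n \to z$. For large $n$ choose paths $\omega_n$ from $z$ to $z_n$, with diameters tending to $0$. Then $F(z_n,\cdot)$ is homotopic in $A$ to $F(\omega_n,0)^{-1} * F(z,\cdot) * F(\omega_n,1)$, and Lemma~\ref{lem:cont} applies.
\end{proof}

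\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The first assertion follows from the second with $Z=S^n$, $n \geq 2$. If $X$ is a Busemann space, the second is Proposition~\ref{prop:maps} with $A=f(Z)$ and $g$ constant.

If $X$ is nonpositively curved, its universal cover $\h X$ is a Busemann space by the Cartan--Hadamard theorem \cite[II.4.1]{BH}. Each compact subset of $\h X$ is a finite union of compact sets which embed in $X$, so $\dim \h X \leq 2$. Lift $f$ to $\h X$, contract the lift within its image, and project.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:continua}]
(1) By Theorem~\ref{thm:main1}, the continuum has a contraction fixing any prescribed point. So it is contractible and locally contractible. A finite-dimensional compactum with these properties is an absolute retract \cite[Chapter V]{Borsuk}.

(2) Let $f=(f_1,f_2): S^n \to Y_1 \times Y_2$, where $n \geq 2$ and $\dim Y_i \leq 1$. Factor $f_i = l_i \circ m_i$, with $m_i: S^n \to D_i$ a monotone surjection and $l_i$ light. The Peano continuum $D_i$ is unicoherent, being a monotone image of $S^n$. Its dimension is at most $1$, because $l_i$ is light. So $D_i$ is a dendrite (cf.\ \cite{CF57}), and a geodesic metric \cite{Bing} makes it an $\mathbb{R}$-tree. Thus $D_1 \times D_2$ is a CAT(0) space of dimension at most $2$, and $(m_1,m_2)$ contracts within its image. Composing with $l_1 \times l_2$ contracts $f$ within its image.
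\end{proof}

\section{Proof of Theorem \ref{thm:main3}}
\label{sec:proof3}

We use the fact that a surjection between free groups of the same finite rank is an isomorphism. The following consequence goes back to Curtis and Fort \cite{CF59}.

\begin{lem}
\label{lem:free}
If $H$ is a finitely generated subgroup of the limit of an inverse sequence of free groups $F_k$, then $H \to F_k$ is injective for all large $k$.
\end{lem}

\begin{proof}
The images $H_k$ of $H$ are free of bounded rank, and the maps $H_{k+1} \to H_k$ are onto. So the ranks are eventually constant, and these maps are eventually isomorphisms.
\end{proof}

Let $X$ be a complete CAT(0) space with $\dim X \leq 2$. We recall two standard facts. A nonempty closed convex subset of $X$ has a unique point nearest to a given point. A decreasing sequence of nonempty bounded closed convex subsets has nonempty intersection. The next proof adapts Wegner's sweeping argument \cite{Wegner}.

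\begin{lem}
\label{lem:nerve}
The nerve $N$ of a finite family of closed balls $B_i$ in $X$ is homotopy equivalent to a finite graph. So is the open $\varepsilon$-neighborhood of $\bigcup B_i$, for all small $\varepsilon>0$.
\end{lem}

\begin{proof}
By the second fact above, for small $\varepsilon$ the open balls with radii enlarged by $\varepsilon$ also have nerve $N$. By the nerve theorem their union $V$ is homotopy equivalent to $N$. Lemma~\ref{lem:dim} now gives
\begin{equation}
\label{eq:nerve}
H_n(N) \cong H_{n+1}(X,V) = 0 \qquad (n \geq 2),
\end{equation}
and this holds for every finite family of closed balls.

Fix $o \in X$. For a simplex $s$ of $N$, let $z(s)$ be the point of $\bigcap_{i \in s} B_i$ nearest to $o$. List the distinct points $z(s)$ as $z_1,\dots,z_q$, in order of nondecreasing distance from $o$. Let $N_j$ consist of the simplices with $z(s) \in \{z_1,\dots,z_j\}$. If $s' \subset s$, then $z(s')$ either equals $z(s)$ or is strictly nearer to $o$. So $N_j$ is a subcomplex.

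For the same reason $N_j = N_{j-1} \cup \Delta$, where $\Delta$ is the simplex spanned by all the balls containing $z_j$. Moreover, $M = \Delta \cap N_{j-1}$ consists of the faces $s$ of $\Delta$ with $d(o,z(s)) < d(o,z_j)$. We claim that each component of $M$ is contractible.

If $M \neq \emptyset$, there is a closed ball $B$ about $o$ which meets $\bigcap_{i \in s} B_i$ for exactly those faces $s$ of $\Delta$ that lie in $M$. Let $I$ be a nonempty set of vertices of $M$, and let $M_I$ be the full subcomplex it spans. The nerve of the family consisting of $B$ and the $B_i$, $i \in I$, is the union of a simplex and a cone which meet in $M_I$. By \eqref{eq:nerve}, $H_n(M_I)=0$ for all $n \geq 1$. A shortest essential edge loop in $M$ would be a full subcomplex homeomorphic to a circle, so there is none. The components of $M$ are thus simply connected and acyclic, which proves the claim.

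Up to homotopy, then, $N_j$ is obtained from $N_{j-1}$ by attaching the cone on a finite, possibly empty, set. The lemma follows by induction.
\end{proof}

Let $A \subset X$ be compact. By Lemma~\ref{lem:nerve}, $A$ has a neighborhood basis $V_1 \supset V_2 \supset \cdots$ of sets homotopy equivalent to finite graphs. By Theorem~\ref{thm:main2}(4), $\pi_1(A,p)$ embeds in $\varprojlim \pi_1(V_k,p)$. It is locally free by Lemma~\ref{lem:free}.

Now let $A$ be arbitrary, and let $H \subset \pi_1(A,p)$ be generated by finitely many loops. For each compact $C \subset A$ containing these loops, they generate a free subgroup $H_C$ of $\pi_1(C,p)$. Choose $C$ so that $H_C$ has least rank. Then $H_C \to H_{C'}$ is an isomorphism for every compact $C'$ with $C \subset C' \subset A$. Since homotopies have compact images, $H \cong H_C$ is free.

Finally, by Theorem~\ref{thm:main1} each path component of $A$ has the homology of its fundamental group. That group is a directed union of free groups, so its homology vanishes in degrees $n \geq 2$. This proves Theorem~\ref{thm:main3}.

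\section{Proof of Theorem \ref{thm:main4}}
\label{sec:proof4}

We use CW approximation, and the fact that weak homotopy equivalences are preserved when cells are attached. In particular, attaching $0$-cells and $1$-cells to a space affects neither its asphericity nor its homology in degrees $n \geq 2$. Add to $X$, $A$ and $K$ a new vertex $p$, joined by an edge to one vertex in each component of $K$. We may thus assume that $K$ is nonempty and connected.

\begin{lem}
\label{lem:factor}
Let $(Y,Y_0)$ be a finite CW pair. Every map $f: (Y,Y_0) \to (A,K)$ is homotopic relative to $Y_0$ to a composition $Y \to K \vee R \to A$. Here $R$ is a finite graph, possibly disconnected, the first map agrees with $f$ on $Y_0$, and the second is the inclusion on $K$.
\end{lem}

\begin{proof}
Choose a finite subcomplex $X'$ containing $f(Y)$ and $p$, and a finite connected subcomplex $K'$ with $K \cap X' \subset K' \subset K$. Then $K'$ is the largest subcomplex of $X' \cup K'$ contained in $f(Y) \cup K'$. So we may assume that $X$ is finite and $A$ is compact.

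\smallskip
\emph{Step 1: puncturing the triangles.}
Remove from each triangle $T$ of $X$ a round open disk with closure in the interior of $T$. If $T \not\subset A$, choose this disk disjoint from $A$. Let $X_0$ be what remains, and put $A_0 = A \cap X_0$ and $K_0 = K \cap X_0$. Then $A$ and $K$ arise from $A_0$ and $K_0$ by attaching the same $2$-cells, and $K_0$ deformation retracts to the $1$-skeleton $K^{(1)}$.

The space $X_0$ is $X^{(1)}$ with a cylinder $\partial T \times [0,1]$ attached along $\partial T \times \{0\}$ for each $T$. Give each edge length $1$, and make each cylinder out of three unit squares. The link of a vertex of $X$ becomes the barycentric subdivision of its link in $X$, with edges of length $\pi/2$, so its cycles have length at least $3\pi$. The links of the other vertices are arcs. By the link condition \cite[Chapter II.5]{BH}, $X_0$ is locally CAT(0). So $A_0$ is aspherical by Theorem~\ref{thm:main1}.

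\smallskip
\emph{Step 2: subgroups of $\pi_1(A_0)$.}
Subdivide $X_0$ into edges and squares of side $2^{-k}$, and let $P_k$ be the union of the closed cells meeting $A_0$. Collapse each square of $P_k$ from its upper edge, working down each cylinder row by row. This collapses $P_k$ to a graph containing $K^{(1)}$. So the fundamental groups of $P_k$ are free, and $F=\pi_1(K_0,p)$ is a free factor of $\pi_1(P_k,p)$.

Consider a loop in $A_0$ which is null-homotopic in every $P_k$. It lifts to a loop in the universal cover of a component of $X_0$, which is a proper CAT(0) space. The preimage of $A_0$ there is boundedly compact, and the lifted loop contracts in each of its $\varepsilon$-neighborhoods. By Theorem~\ref{thm:main2}(4), the original loop contracts in $A_0$. Thus $\pi_1(A_0)$ embeds in $\varprojlim \pi_1(P_k)$ at every base point.

By Lemma~\ref{lem:free}, each finitely generated subgroup $H$ of $\pi_1(A_0)$ embeds in some $\pi_1(P_k)$, and so is free. If the base point is $p$ and $H \supset F$, then the Kurosh subgroup theorem gives $H = F * F'$, with $F'$ free of finite rank.

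\smallskip
\emph{Step 3: the factorization.}
Choose a CW complex $W \supset K_0$ and a weak equivalence $W \to A_0$ extending the inclusion. Then $W$ is aspherical, and $W \cup_{K_0} K \to A$ is a weak equivalence. Up to homotopy relative to $Y_0$, the map $f$ therefore factors through $W_1 \cup_{K_0} K$ for some finite subcomplex $W_1 \supset K_0$ of $W$.

Let $C$ be the component of $W_1$ containing $K_0$, and let $H$ be the image of $\pi_1(C,p)$ in $\pi_1(W,p)$. By Step 2, $H$ is the fundamental group of the aspherical complex $K_0 \vee R_C$, where $R_C$ is a finite bouquet of circles. The homomorphisms $\pi_1(C,p) \to H \to \pi_1(W,p)$ are realized by maps $C \to K_0 \vee R_C \to W$ which are the identity on $K_0$. Since $W$ is aspherical and $K_0$ is connected, their composition is homotopic to the inclusion relative to $K_0$. Likewise, the inclusion of any other component of $W_1$ factors up to homotopy through a finite bouquet. Let $R$ be the disjoint union of all these bouquets, and extend the maps by the identity on $K$.
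\end{proof}

Every homotopy or homology class of $A$ is carried by a map of a finite complex. Apply Lemma~\ref{lem:factor} with $Y_0=\emptyset$. It shows that $H_n(K) \to H_n(A)$ is onto for $n \geq 2$. It also shows that $A$ is aspherical if $K$ is, since $K \vee R$ is then aspherical.

For general $Y_0$, the retraction $K \vee R \to K$ shows that $f\res_{Y_0}$ extends to a map $Y \to K$. So a sphere in $K$ which contracts in $A$ contracts in $K$, and a cycle in $K$ which bounds in $A$ bounds in $K$. Thus $\pi_n(K) \to \pi_n(A)$ and $H_n(K) \to H_n(A)$ are injective, and Theorem~\ref{thm:main4} follows.

\end{document}
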